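\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\SL{{\rm SL}}
\def\SO{{\rm SO}}
\def\SU{{\rm SU}}
\def\Ad{{\rm Ad}\,}
\def\diag{{\rm diag}}
\def\supp{{\rm supp}\,}
\def\cN{{\cal N}}
\def\cH{{\cal H}}
\def\cI{{\cal I}}

\begin{document}

\title{Dynamical Borel--Cantelli lemmas\\ for unipotent translations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a lattice in a simple linear Lie group $G$, and let $g\in G$ have unbounded powers. We prove that every sequence of balls $B_n$ in a bounded part of $G/\Gamma$ with $\sum\mu(B_n)=\infty$ is strongly Borel--Cantelli: for almost every $x$, the number of $n\le N$ with $g^nx\in B_n$ is asymptotic to $\sum_{n\le N}\mu(B_n)$. The centers and radii are arbitrary, and the error term has a power saving. The main case is that of unipotent $g$. In particular, the time-one horocycle map of any compact hyperbolic surface has the shrinking target property, although its entropy is zero. A Besicovitch set shows that the balls cannot be allowed to escape into a cusp.
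\end{abstract}

\section{Introduction}

Suppose that a map $T$ preserves a probability measure $\mu$ on a space $X$. Given measurable sets $A_n\subset X$, write
$$
 S_N(x)=\#\{n\le N:\ T^nx\in A_n\},\qquad E_N=\sum_{n\le N}\mu(A_n).
$$
If $E_N$ is bounded, then so is $S_N(x)$ for almost every $x$. From now on $E_N\to\infty$. We use the terminology of Chernov and Kleinbock \cite{CK}.\medskip

\noindent{\bf Definition}. The sequence $\{A_n\}$ is {\sl Borel--Cantelli} (BC) if $S_N\to\infty$ almost everywhere, and {\sl strongly Borel--Cantelli} (sBC) if $S_N/E_N\to1$ almost everywhere.\medskip

Every nontrivial system has sequences that are not BC \cite[Proposition 1.6]{CK}, so the shape of the targets must be restricted. On a manifold the basic question is which systems make {\em every sequence of balls} BC. The weaker requirement that this hold for concentric balls is called the {\sl shrinking target property} \cite{Fa}.

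The usual way to a positive answer is through the correlations
$R_{mn}=\mu(T^{-m}A_m\cap T^{-n}A_n)-\mu(A_m)\mu(A_n)$ and the condition
$$
 {\rm (SP)}\qquad \sum_{m,n=M}^N R_{mn}\le C\sum_{n=M}^N\mu(A_n)\quad\mbox{for all }M\le N.
$$
By a lemma of Schmidt and Sprind\v zuk \cite{Sp}, it implies $S_N=E_N+O(E_N^{1/2+\eps})$ almost everywhere. Philipp \cite{Ph} obtained this estimate for intervals under the $\beta$-transformations and the Gauss map. Chernov and Kleinbock \cite{CK} verified (SP) for Gibbs measures and suitable cylinders and rectangles. For balls there is the following result.

\begin{theorem}[\cite{Do}]\label{tmD}
For an Anosov diffeomorphism preserving a smooth measure, every sequence of balls with $E_N\to\infty$ is sBC.
\end{theorem}

Dolgopyat also treats a class of partially hyperbolic maps. Borel--Cantelli lemmas for partially hyperbolic translations of homogeneous spaces were proved by Kleinbock and Margulis \cite{KM}, Maucourant \cite{Ma}, and Kleinbock and Zhao \cite{KZ}. All these results rely on exponential divergence of orbits. Without it, the known statements are largely negative.

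\begin{theorem}[\cite{Fa}]
No translation of a torus has the shrinking target property. There is an analytic volume preserving map of the $3$-torus which is mixing of all orders and does not have this property.
\end{theorem}

A polynomial rate of mixing does not suffice either \cite{GRS}.

The most important systems between the elliptic and the hyperbolic ones are unipotent translations of $G/\Gamma$; see \cite{At} for a survey. They have zero entropy, and their correlations may decay as an arbitrarily small power of time. The closest earlier work is that of Kelmer \cite{Ke} and of Kelmer and Yu \cite{KY}. It concerns {\sl spherical} targets, which are sets invariant under a maximal compact subgroup.

\begin{theorem}[\cite{KY}]
Let $T$ be the time-one map of an unbounded one-parameter subgroup of $G$. If its spherical matrix coefficients on $L^2_0(G/\Gamma)$ are $O(|t|^{-\eta})$ in operator norm for some $\eta>1$, then every sequence of spherical sets with $E_N\to\infty$ is sBC. If $G$ is locally isomorphic to $\SO(n,1)$, $n\ge3$, or to $\SU(n,1)$, $n\ge2$, then every decreasing sequence of spherical sets with $E_N\to\infty$ is BC.
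\end{theorem}

Small balls are far from spherical, and for them the standard mixing estimates lose a power of the radius. In this paper we prove that the conclusion of Theorem~\ref{tmD} nevertheless holds for {\em every} ergodic translation of a compact quotient of a simple linear Lie group. We know of no earlier smooth system of zero entropy with the shrinking target property.

For unipotent translations we do not estimate the individual $R_{mn}$. In a spectral model of the flow, the time-$n$ map is multiplication by $e^{in\xi}$. If the targets were slowly varying functions of $\xi$, the large sieve \cite{Mo} would make their translates almost orthogonal, wherever the targets are placed. They are not slowly varying. However, the Casimir equation forces them to oscillate near one of two frequencies, and these frequencies do not depend on the target. This turns out to be enough.

The use of the Casimir operator as a differential equation goes back, in this subject, to Ratner \cite{Ra} and Burger \cite{Bu}. The spectral model is used in \cite{FFT}. The functionals $D_l$ below are invariant distributions of the kind studied by Flaminio and Forni \cite{FF}.

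\section{Statement of results}

Let $G$ be a connected Lie group of dimension $d$, let $\Gamma$ be a lattice in $G$, and let $\mu$ be the invariant probability measure on $X=G/\Gamma$. Fix a right invariant Riemannian metric on $G$ and give $X$ the quotient metric. We write $B(y,r)$ for open balls in $X$, and $\partial_\eps A$ for the $\eps$-neighborhood of the boundary of $A$.\medskip

\noindent{\bf Definition}. A sequence of Borel sets $A_n\subset X$ is {\sl round} if there are a compact set $Y\subset X$, a constant $C$, points $y_n\in Y$ and radii $0\le r_n\le C$ such that
$$
 A_n\subset B(y_n,r_n),\qquad \mu(A_n)\ge r_n^d/C,\qquad
 \mu(\partial_\eps A_n)\le C\eps r_n^{d-1}\quad(0<\eps\le r_n).
$$

Spheres of bounded radius $r$ have area $O(r^{d-1})$. Hence any sequence of balls contained in a fixed compact set is round. If $X$ is compact, this covers all sequences of balls. No relation between different $A_n$ is assumed.

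We call $G$ {\sl simple linear} if its Lie algebra is simple and it has a faithful finite dimensional representation. All center-free simple groups are of this kind.

\begin{theorem}\label{tm1}
Let $G$ be simple linear, let $g\in G$ have unbounded powers, and put $Tx=gx$. There is $\theta\in[1/2,1)$, depending only on $G$, $\Gamma$ and $g$, with the following property. Every round sequence with $E_N\to\infty$ is sBC, and for almost every $x$ and every $\eps>0$
\begin{equation}\label{main}
 S_N(x)=E_N+O\big(E_N^{\theta+\eps}\big).
\end{equation}
One can take $\theta=1/2$ if $G$ has real rank at least two, or if $\Ad g$ has an eigenvalue off the unit circle.
\end{theorem}

The case of an eigenvalue off the unit circle is essentially known \cite{Do,KZ} and is included for completeness.

\begin{corollary}\label{cor}
Let $G$ be noncompact and simple linear, let $X$ be compact, and let $Tx=gx$. Then $T$ is ergodic $\iff$ every sequence of balls with $E_N\to\infty$ is BC $\iff$ every such sequence is sBC.
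\end{corollary}

\noindent{\bf Examples}.\\
{\bf 1}. Let $T$ be the time-one horocycle map on the unit tangent bundle of a compact hyperbolic surface. For any centers $y_n$ and radii $r_n$, almost every orbit satisfies $T^nx\in B(y_n,r_n)$ infinitely often if and only if $\sum r_n^3=\infty$. The proof gives $\theta=1/2$ if the first positive Laplace eigenvalue is at least $1/4$, and $\theta=1-\sigma$ if it equals $\sigma(1-\sigma)$ with $\sigma<1/2$. The same exponent governs the deviation of ergodic integrals \cite{FF}.\\
{\bf 2}. On $\SL_n(\R)/\SL_n(\Z)$, formula (\ref{main}) holds with $\theta=1/2$ for every unipotent $g\ne e$. For $n=2$ this uses the absence of small eigenvalues on the modular surface.\\
{\bf 3}. Some of the $A_n$ may be empty. So Theorem~\ref{tm1} also applies to the events $g^{n_k}x\in A_k$ along any increasing sequence of integers $n_k$, such as the squares or the primes.\medskip

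The method is not confined to simple groups. Write $u_t=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$, and let $L^2_0(X)$ be the space of functions of mean zero.

\begin{theorem}\label{tm2}
Let $G$ be any connected Lie group, and let $\iota:\SL_2(\R)\to G$ be a nontrivial homomorphism such that the resulting representation of $\SL_2(\R)$ on $L^2_0(X)$ is tempered. Put $Tx=\iota(u_1)x$. Then every round sequence with $E_N\to\infty$ satisfies {\rm(\ref{main})} with $\theta=1/2$.
\end{theorem}

The last theorem shows that the compact set $Y$ cannot be dropped.

\begin{theorem}\label{tm3}
Let $X=\SL_2(\R)/\SL_2(\Z)$ and $Tx=u_1x$. There is a sequence of balls $B_n\subset X$, with radii tending to zero and $\sum\mu(B_n)=\infty$, such that almost every $x$ satisfies $T^nx\in B_n$ for only finitely many $n$.
\end{theorem}

\noindent{\bf Remark}. Theorem~\ref{tm2} applies to irreducible lattices in semisimple groups without compact factors whenever $\iota$ is nontrivial on a simple factor of rank at least two (use Fact 2 of Section~\ref{secS}). We do not settle the case of a unipotent element lying in the rank one factors of a group that is not simple.

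\section{Proofs for unipotent translations}\label{secU}

The constants implied in $\ll$ may depend on the system, on the constants in the definition of roundness, and on $\eps$. We put $\pi(h)\phi(x)=\phi(h^{-1}x)$ and $\phi^0=\phi-\mu(\phi)$. Elements of the Lie algebra ${\mathfrak g}$ act through the derivative of $\pi$. Unmarked norms are $L^2$ norms.

Let $B_G(r)$ be the ball about $e$ in $G$, so that $B(y,r)=B_G(r)y$. Choose $c_0>0$ such that no nontrivial element of $B_G(3c_0)$ fixes a point of $Y$. If $y\in Y$, $r\le c_0$, $h\in B_G(c_0)$, and both $z$ and $hz$ lie in $B(y,r)$, then $h\in B_G(2r)$. Cutting the range of $t$ into short intervals, we obtain
\begin{equation}\label{one}
 \big|\{t\in[0,\tau]:\ \exp(tZ)z\in B(y,r)\}\big|\ll r(1+\tau)
\end{equation}
for all $z\in X$, $y\in Y$, $r,\tau>0$ and unit vectors $Z\in{\mathfrak g}$. For $r>c_0$ this is trivial.

In this section we fix a nontrivial homomorphism $\iota:\SL_2(\R)\to G$ and suppress it from the notation. We assume that the flow $u_t$ is ergodic on $X$, and $T=u_1$. Put
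$$
 H=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\quad
 U=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad
 V=\begin{pmatrix}0&0\\1&0\end{pmatrix},
$$
$a_t=\exp tH$ and $v_t=\exp tV$. The argument for (\ref{one}), with two parameters, gives
\begin{equation}\label{two}
 \big|\{(p,t)\in[\tfrac12,\tfrac32]\times[0,\tau]:\ \diag(p,p^{-1})u_tz\in B(y,r)\}\big|\ll r^2(1+\tau).
\end{equation}

Our first lemma is a transversality estimate in the spirit of C\'ordoba's bound for crossing tubes \cite{Co}.

\begin{lemma}\label{lmG}
Let $B=B(y,r)$ with $y\in Y$, and let $1\le\tau\le1/r$. Then
$$
 \int_{-\tau}^{\tau}\mu(B\cap u_{-t}B)\,dt\ll r^{d+1}\log(2\tau).
$$
\end{lemma}

{\em Proof}. The integrand is even, and by (\ref{one}) the range $[0,1]$ contributes $O(r^{d+1})$. It suffices to prove the same bound for each range $[\tau,2\tau]$ with $1\le\tau\le1/r$. For $t$ in this range and $|w|\le r/4$, put $p=1+tw\in[\frac12,\frac32]$ and $t'=t/p$. Then
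$$
 u_tv_w=v_{w/p}\,\diag(p,p^{-1})\,u_{t'} .
$$
The map $(t,w)\mapsto(p,t')$ is injective, and $dt\,dw=(p/t)\,dp\,dt'$. Let $B'=B(y,C'r)$ with a large constant $C'$. By the invariance of $\mu$ and (\ref{two}),
\begin{align*}
 \frac r2\int_\tau^{2\tau}\mu(B\cap u_{-t}B)\,dt
 &=\int_X\iint 1_B(v_wz)\,1_B(u_tv_wz)\,dw\,dt\,d\mu(z)\\
 &\ll\frac1\tau\int_{B'}\int_0^{4\tau}\!\!\int_{1/2}^{3/2}1_{B'}\big(\diag(p,p^{-1})u_{t'}z\big)\,dp\,dt'\,d\mu(z)\\
 &\ll r^{d+2}.\qquad\Box
\end{align*}

\noindent{\bf The spectral model}. A unitary representation of the group $\{a_tu_x\}$ without $u$-invariant vectors is a sum of copies of the two representations on $L^2(\R)$ in which $a_t$ is translation by $t$ and $u_x$ is multiplication by $\exp(\pm ixe^s)$. This is the Gelfand--Naimark theorem. The Casimir operator $\Omega=H^2-H+UV$ is essentially self-adjoint and commutes with the group, so it acts on the multiplicity spaces. Diagonalizing it there, we identify $L^2_0(X)$ with a space $L^2(\R\times{\cal Z},ds\,d\nu(z))$ so that
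$$
 \pi(u_x)f=\exp(\pm ixe^s)f,\qquad Hf=\partial_sf,\qquad \Omega f=c(z)f.
$$
The sign and the real number $c(z)$ depend only on $z$. If $f$ is a smooth vector, then for almost every $z$
\begin{equation}\label{ode}
 f''-f'-cf=\mp ie^s\,Vf ,
\end{equation}
where primes denote derivatives in $s$.

Let $P(\delta)$ be the restriction to $\{e^s\le\delta\}$. For $j\in\Z$, let $P_j$ and $\tilde P_j$ be the restrictions to $\{j-2\le s\le j-1\}$ and $\{j-3\le s\le j\}$. Since $|\delta\int_0^{1/\delta}e^{it\xi}dt|\ge1/2$ for $|\xi|\le\delta$, every $\psi\in L^2(X)$ satisfies
\begin{equation}\label{fejer}
 \|P(\delta)\psi^0\|^2\le4\Big\|\delta\int_0^{1/\delta}\pi(u_t)\psi\,dt\Big\|^2
 \le4\delta\int_{-1/\delta}^{1/\delta}|\la\pi(u_t)\psi,\psi\ra|\,dt .
\end{equation}

The next lemma is what allows the centers to move.

\begin{lemma}[Large sieve]\label{lmS}
Let $\cN\subset\Z$ be finite, and let $f_n\in L^2_0(X)$, $n\in\cN$, be smooth vectors. Let $\delta=e^j$ and $W\ge1$. Then, with an absolute implied constant,
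$$
 \Big\|P_j\sum_{n\in\cN}\pi(u_{-n})f_n\Big\|^2\ll
 \min\Big(\#\cN,\,1+\frac W\delta\Big)
 \sum_{n\in\cN}\Big(\|\tilde P_jf_n\|^2+\frac{\delta^2}{W^4}\|\tilde P_jVf_n\|^2\Big).
$$
\end{lemma}

{\em Proof}. We prove the inequality for fixed $z$; integration in $z$ then gives the lemma. On $I=[-3,0]$ put $w_n(s)=e^{-s/2}f_n(s+j,z)$. By (\ref{ode}),
$$
 w_n''+\Lambda w_n=\eta_n,\qquad \Lambda=-c-\tfrac14,\qquad |\eta_n(s)|\ll\delta\,|Vf_n(s+j,z)| .
$$
Put $\beta_n=\|w_n\|_{L^2(I)}+W^{-2}\|\eta_n\|_{L^2(I)}$. Fix a smooth function $\chi$ supported in $I$ and equal to $1$ on $[-2,-1]$. Then $h_n=\chi w_n$ satisfies
$$
 h_n''+\Lambda h_n=\chi\eta_n+2(\chi'w_n)'-\chi''w_n .
$$
Let $\ell=\sqrt{\max(\Lambda,0)}$, let $\zeta$ be the Fourier variable, and put $\Delta=\big||\zeta|-\ell\big|$. We have $|\Lambda-\zeta^2|\ge\Delta\max(\Delta,|\zeta|)$. Hence, wherever $\Delta\ge W$,
$$
 \frac\Delta W|\hat h_n|\le W^{-2}|\widehat{\chi\eta_n}|+2|\widehat{\chi'w_n}|+|\widehat{\chi''w_n}| .
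$$
It follows that $\|(1+\Delta/W)\hat h_n\|\ll\beta_n$. Splitting $\hat h_n$ according to the sign of $\zeta$, we get
$$
 h_n=e^{i\ell s}h_n^++e^{-i\ell s}h_n^-,\qquad
 \|h_n^\pm\|+W^{-1}\|(h_n^\pm)'\|\ll\beta_n .
$$

The factors $e^{\pm i\ell s}$ do not depend on $n$. So it is enough to estimate the sum of $\exp(in\delta e^s)h_n^+(s)$ in $L^2([-2,-1])$, the other choices of signs being the same. Put $k_n(\xi)=\tilde\chi(\xi)h_n^+(\log\xi)$, where $\tilde\chi\in C_c^\infty(0,\infty)$ equals $1$ on $[e^{-2},e^{-1}]$. Then $\|k_n\|+W^{-1}\|k_n'\|\ll\beta_n$. By the Plancherel and Cauchy--Schwarz formulas,
\begin{align*}
 \Big\|\sum_ne^{in\delta\xi}k_n\Big\|^2
 &=\frac1{2\pi}\int\Big|\sum_n\hat k_n(\zeta-n\delta)\Big|^2d\zeta\\
 &\le\Big(\sup_\zeta\sum_{n\in\cN}\frac1{1+(\zeta-n\delta)^2/W^2}\Big)\sum_n\big(\|k_n\|^2+W^{-2}\|k_n'\|^2\big).
\end{align*}
The supremum is at most $\min(\#\cN,1+\pi W/\delta)$. $\Box$\medskip

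We also need to know how much of a target lies at low frequencies.\medskip

\noindent{\bf Definition}. A smooth vector $f\in L^2_0(X)$ is {\sl tame} if $\|P(\delta)f\|=O(\delta^b)$ as $\delta\to0$, for every $b<1/2$.\medskip

The constant here may depend on $f$ in any way. The following lemma makes it explicit.

\begin{lemma}\label{lmT}
If $f$ is tame, $0<b<1/2$ and $0<\delta\le\rho$, then
$$
 \|P(\delta)f\|\le C_b\,(\delta/\rho)^b\big(\|P(\rho)f\|+\rho\,\|P(\rho)Vf\|\big),
$$
where $C_b$ depends only on $b$.
\end{lemma}

{\em Proof}. Fix $z$ and put $w(s)=f(s+\log\rho,z)$. By (\ref{ode}), $w''-w'-cw=\eta$ with $|\eta(s)|=\rho e^s|Vf(s+\log\rho,z)|$. The polynomial $x(x-1)$ takes different values at $b$ and at $(2b+1)/4$. So one of these two numbers, call it $b'$, satisfies $|b'(b'-1)-c|\gg_b1$.

Let $\chi$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Since $f$ is tame, $h=e^{-b's}\chi w$ lies in $L^2(\R)$ for almost every $z$. It satisfies
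$$
 \big((\partial_s+b')^2-(\partial_s+b')-c\big)h=e^{-b's}\big(\chi\eta+2(\chi'w)'-(\chi''+\chi')w\big).
$$
The symbol of the operator on the left is
$$
 b'(b'-1)-c-\zeta^2+i(2b'-1)\zeta .
$$
Its modulus is $\gg_b1+|\zeta|$: use the real part for small $\zeta$ and the imaginary part otherwise. Therefore $\|h\|$ is bounded by a constant times the $H^{-1}$ norm of the right side. As $b\le b'<1$, this gives
$$
 \|e^{-bs}w\|_{L^2(-\infty,0)}\ll_b\|w\|_{L^2(-\infty,0)}+\|e^{-s}\eta\|_{L^2(-\infty,0)} .
$$
Restrict the left side to $s\le\log(\delta/\rho)$, square, and integrate in $z$. $\Box$\medskip

The targets will be decomposed into pieces of the following kind. A constant $C_0$ is fixed, and implied constants may depend on it.\medskip

\noindent{\bf Definition}. Let $0<r\le1\le L$ and $\rho=r/L$. An $(r,L)$-{\sl atom} is a smooth function $\phi$ supported in a ball $B(y,r)$, $y\in Y$, such that
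$$
 \mu(\supp\phi)\le C_0r^d/L,\qquad |Z_1\cdots Z_k\phi|\le C_0\rho^{-k}
$$
for $0\le k\le2$ and all unit vectors $Z_i\in{\mathfrak g}$.\medskip

All the spectral information that we use is contained in one condition.\medskip

\noindent{\bf (D)} There are finitely many (possibly no) smooth vectors $F_l\in L^2_0(X)$, linear functionals $D_l$ on $C_c^\infty(X)$, and numbers $\kappa_l\in(0,1/2)$ and $\sigma_l\in(0,1)$ with $2\sigma_l<d\kappa_l$, such that\\
(a) $\phi^0-\sum_lD_l(\phi)F_l$ is tame for every $\phi\in C_c^\infty(X)$;\\
(b) $\|P(\delta)F_l\|\ll\delta^{\kappa_l}$;\\
(c) $|D_l(\phi)|\ll\mu(\supp\phi)\,\rho^{-2\sigma_l}$ for every $(r,L)$-atom $\phi$.\medskip

Let $\kappa$ be the smallest of $1/2$ and the numbers $\kappa_l$. Put $\omega=0$ if all $\sigma_l\le1/2$, and $\omega=1$ otherwise. By (c),
\begin{equation}\label{Dl}
 |D_l(\phi)|\ll L^\omega r^{d-2\sigma_l}.
\end{equation}

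\begin{lemma}\label{lmM}
Assume {\rm(D)}, and let $\eps>0$ be small. For an $(r,L)$-atom $\phi$ put
$$
 m(\delta)=\|P(\delta)\phi^0\|^2+\min(\delta,\rho)^2\|P(\delta)V\phi\|^2 .
$$
{\rm(i)} If $\delta\ge1$, then $m(\delta)\ll r^d\rho\delta$.\\
{\rm(ii)} If $\rho\le\delta\le1$, then $m(\delta)\ll L^{3\eps}r^d\rho\,\delta^\eps$.\\
{\rm(iii)} If $\delta\le\rho$, then
$$
 m(\delta)\ll L^{3\eps}r^d\rho^{1+\eps}(\delta/\rho)^{1-\eps/2d}+L^{2\omega}\sum_lr^{2d-4\sigma_l}\delta^{2\kappa_l}.
$$
\end{lemma}

{\em Proof}. Let $A=\supp\phi\subset B=B(y,r)$. Both $|\phi|$ and $\rho|V\phi|$ are $\ll1_A$. For $\delta\ge1$, formulas (\ref{fejer}) and (\ref{one}) give
$$
 m(\delta)\ll\delta\int_{-1}^1\mu(A\cap u_{-t}B)\,dt\ll\delta r\mu(A)\ll r^d\rho\delta .
$$

Let $\rho\le\delta\le1$. First, $m(\delta)\le m(1)\ll r^d\rho$. Second, put $\delta'=\max(\delta,r)\le L\delta$. By (\ref{fejer}) and Lemma~\ref{lmG},
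$$
 m(\delta)\le m(\delta')\ll r^{d+1}\delta'\log(2/\delta')\ll r^d\rho\,L^{3/2}\delta^{1/2}.
$$
The geometric mean of the two bounds, with weights $1-2\eps$ and $2\eps$, is (ii).

Let $\delta\le\rho$, and define $b$ by $2b=1-\eps/2d$. For small $\eps$ we have $b\ge\kappa_l$ for all $l$. The vector $f=\phi^0-\sum D_l(\phi)F_l$ is tame. By (b), and since $\rho\le\rho^{\kappa_l}$,
$$
 \|P(\rho)f\|+\rho\|P(\rho)Vf\|\ll m(\rho)^{1/2}+\sum_l|D_l(\phi)|\rho^{\kappa_l}.
$$
Lemma~\ref{lmT} and (b) now give
$$
 \|P(\delta)\phi^0\|\ll(\delta/\rho)^bm(\rho)^{1/2}+\sum_l|D_l(\phi)|\delta^{\kappa_l}.
$$
Also $\delta^2\|P(\delta)V\phi\|^2\le(\delta/\rho)^2m(\rho)$. So (iii) follows from (ii) and (\ref{Dl}). $\Box$

\begin{proposition}\label{prV}
Assume {\rm(D)}. Let $\cN\subset\Z$ be finite, and let $\phi_n$ be an $(r_n,L)$-atom for each $n\in\cN$, with the same $L$. If $E\ge\max(1,\sum r_n^d)$, then for small $\eps>0$
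$$
 \Big\|\sum_{n\in\cN}\phi_n^0\circ u_n\Big\|^2\ll L^{3\eps}E^{1+\eps}+L^{2\omega}E^{2-2\kappa}.
$$
\end{proposition}

{\em Proof}. Group the indices according to the size of $r_n$. After changing $C_0$ we may assume that each $r_n$ equals $e^{-i}$ for some integer $i\ge0$. Let $N_i$ be the number of $n$ with $r_n=e^{-i}$, let $\Phi_i$ be the corresponding part of the sum, and put ${\cal E}_i=N_ie^{-id}$. Thus $\sum{\cal E}_i\ll E$.

Fix $i$, and write $r=e^{-i}$, $\rho=r/L$ and $\delta=e^j$. We apply Lemma~\ref{lmS} to $\Phi_i$ with $W=(1+\delta/\rho)^{1/2}$. Then $\delta/W^2\le\min(\delta,\rho)$. Hence each term of the sum on the right in that lemma is at most the quantity $m(\delta)$ of Lemma~\ref{lmM}.

{\em Case 1}: $\delta>1$. Put $x=\rho\delta$. Then $1+W/\delta\ll1+x^{-1/2}$, and each term is $\ll r^dx$ by (i). Each term is also $\ll r^dx^{-2}$, because $\|\tilde P_j\psi\|\ll\delta^{-1}\|U\psi\|$ for $\psi=\phi_n^0$ and for $\psi=\rho V\phi_n$. Therefore
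$$
 \|P_j\Phi_i\|^2\ll{\cal E}_i\min(x,x^{-1})^{1/2}={\cal E}_i\,e^{-|j-i-\log L|/2}.
$$
By Young's inequality for convolutions on $\Z$,
\begin{equation}\label{high}
 \sum_{j>0}\Big\|P_j\sum_i\Phi_i\Big\|^2\ll\sum_j\Big(\sum_i{\cal E}_i^{1/2}e^{-|j-i-\log L|/4}\Big)^2\ll E .
\end{equation}

{\em Case 2}: $\rho\le\delta\le1$. Now $1+W/\delta\ll(\rho\delta)^{-1/2}$, and (ii) gives
$$
 \|P_j\Phi_i\|^2\ll L^{3\eps}{\cal E}_i(\rho/\delta)^{1/2}\delta^\eps .
$$
The sum over these $j$ is $\ll L^{3\eps}{\cal E}_ir^\eps$.

{\em Case 3}: $\delta<\rho$. The first factor in Lemma~\ref{lmS} is $\ll\min(N_i,e^{-j})$. For $0<\beta<1$,
$$
 \sum_{j\in\Z}\min(N_i,e^{-j})e^{\beta j}\ll_\beta N_i^{1-\beta}.
$$
Use this in (iii), with $\beta=1-\eps/2d$ and with $\beta=2\kappa_l$, and substitute $N_i={\cal E}_ir^{-d}$. The sum of $\|P_j\Phi_i\|^2$ over these $j$ is
$$
 \ll L^{3\eps}{\cal E}_i^{1+\eps/2d}r^{\eps/2}+L^{2\omega}\sum_l{\cal E}_i^{2-2\kappa_l}r^{2(d\kappa_l-2\sigma_l)}.
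$$

All the powers of $r$ in Cases 2 and 3 are positive. So, for some $\gamma>0$,
$$
 \sum_{j\le0}\|P_j\Phi_i\|^2\ll e^{-\gamma i}\big(L^{3\eps}E^{1+\eps}+L^{2\omega}E^{2-2\kappa}\big).
$$
Sum over $i$ by the triangle inequality and add (\ref{high}). $\Box$\medskip

The passage from second moments to almost sure estimates is standard.

\begin{lemma}\label{lmAS}
Let $\theta\ge1/2$ and $E_N\to\infty$. Suppose that for every $\eps>0$
\begin{equation}\label{var}
 \big\|(S_N-S_M)-(E_N-E_M)\big\|\ll(E_N-E_M)^{\theta+\eps}
\end{equation}
whenever $E_N-E_M\ge1$. Then {\rm(\ref{main})} holds almost everywhere.
\end{lemma}

{\em Proof}. Choose $0=N_0<N_1<\cdots$ with $1\le E_{N_{k+1}}-E_{N_k}\le2$. For $k\le2^m$, the interval $(0,k]$ is a union of dyadic intervals of different lengths. There are $2^{m-i}$ dyadic intervals of length $2^i$ in $(0,2^m]$. Hence
$$
 \Big\|\max_{k\le2^m}|S_{N_k}-E_{N_k}|\Big\|\ll\sum_{i\le m}2^{(m-i)/2}2^{i(\theta+\eps)}\ll2^{m(\theta+\eps)}.
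$$
By Chebyshev's inequality and the convergence case of the Borel--Cantelli lemma, almost surely this maximum is at most $2^{m(\theta+2\eps)}$ for all large $m$. The monotonicity of $S_N$ and $E_N$ takes care of the remaining $N$. $\Box$

\begin{proposition}\label{prU}
Assume {\rm(D)}, and let $T=u_1$. Then every round sequence with $E_N\to\infty$ satisfies {\rm(\ref{main})} with $\theta=1-\kappa/(1+\omega)$.
\end{proposition}

{\em Proof}. Rescaling the metric, we may assume that $6r_n\le1$. For $0<t\le1$ choose a smooth probability density on $G$, supported in $B_G(t)$, whose derivatives of order $k$ have $L^1$ norm $O(t^{-k})$. Let $J_t$ be the convolution with it. Then $J_t1_A=1_A$ outside $\partial_tA$.

We verify (\ref{var}). Put $E=E_N-E_M\ge1$, and choose an integer $K\ge1$ with $2^K\asymp E^{\kappa/(1+\omega)}$. For $M<n\le N$ with $r_n>0$ put
$$
 \phi_{n,0}=J_{r_n}1_{A_n},\qquad
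 \phi_{n,k}=\big(J_{2^{-k}r_n}-J_{2^{1-k}r_n}\big)1_{A_n}\quad(1\le k\le K).
$$
Let $\psi_n$ be the result of applying $J_{2^{-K}r_n}$ to the indicator of $\partial_{2^{1-K}r_n}A_n$. By roundness, for a suitable $C_0$, the function $\phi_{n,k}$ is a $(6r_n,2^k)$-atom and $\psi_n$ is a $(6r_n,2^K)$-atom. Moreover,
$$
 \Big|1_{A_n}-\sum_{k=0}^K\phi_{n,k}\Big|\le\psi_n,\qquad
 \sum_n\mu(\psi_n)\ll2^{-K}E,\qquad \sum_nr_n^d\ll E .
$$
The left side of (\ref{var}) is therefore at most
$$
 \sum_{k=0}^K\Big\|\sum_n\phi_{n,k}^0\circ u_n\Big\|+\Big\|\sum_n\psi_n^0\circ u_n\Big\|+2\sum_n\mu(\psi_n).
$$
By Proposition~\ref{prV} this is
$$
 \ll K\big(E^{1/2+2\eps}+2^{\omega K}E^{1-\kappa}\big)+2^{-K}E\ll E^{\theta+3\eps}.
$$
Now apply Lemma~\ref{lmAS}. $\Box$\medskip

{\em Proof of Theorem~\ref{tm2}}. In a tempered representation of $\SL_2(\R)$, the matrix coefficients of smooth vectors are bounded by a multiple of the Harish-Chandra function \cite{CHH}. Thus
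$$
 |\la\pi(u_t)f,f\ra|\ll_f\frac{\log(2+|t|)}{1+|t|}.
$$
So the flow is ergodic, and every smooth vector is tame by (\ref{fejer}). Condition (D) holds with no $F_l$, and Proposition~\ref{prU} gives $\theta=1/2$. $\Box$

\section{Proofs for simple groups}\label{secS}

In this section $G$ is noncompact and simple linear. Let $\iota:\SL_2(\R)\to G$ be a nontrivial homomorphism. The flow $u_t$ is ergodic by Moore's theorem. Choose a Cartan involution of $G$ extending that of $\SL_2(\R)$, and let $K\supset\iota(\SO(2))$ be the corresponding maximal compact subgroup. We use the following known facts.\medskip

\noindent{\bf Fact 1} (\cite{CHH}). A unitary representation of $\SL_2(\R)$ is tempered if the matrix coefficients of a dense set of vectors belong to $L^{2+\eps}$ for all $\eps>0$.\medskip

\noindent{\bf Fact 2} (\cite[Theorem 1.1]{Oh}, applied to the highest root). Let $G$ have real rank at least two. In any unitary representation without invariant vectors, $K$-finite vectors $v,w$ satisfy
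\begin{equation}\label{oh}
 |\la\pi(h)v,w\ra|\ll_{v,w,\eps}\|\Ad h\|^{-1/2+\eps},\qquad h\in G.
\end{equation}

\noindent{\bf Fact 3}. If $G$ has real rank one, then (\ref{oh}) holds in every irreducible unitary representation without $K$-fixed vectors. This is read off from the unitary dual \cite{Hi,Kr,BB}. Such a representation is either tempered, or is a Langlands quotient whose real parameter is smaller than that of the trivial representation by at least half of the longest restricted root.\medskip

We have $\|\Ad\iota(h)\|\gg\|h\|^2$ for $h\in\SL_2(\R)$. So, by Fact 1, a representation satisfying (\ref{oh}) has tempered restriction to $\SL_2(\R)$.

Now let $G$ have rank one. Let $N$ and $\bar N$ be the horospherical subgroups expanded and contracted by $a_t$, $t>0$, and let $M$ be the centralizer of $H$ in $K$. Write $H=qH_0$, where the simple root takes the value $1$ on $H_0$. Put $b_t=\exp tH_0$, and let $Q$ be the trace of ${\rm ad}\,H_0$ on the Lie algebra of $N$. Since $[H,U]=U$, there are two possibilities:
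\begin{equation}\label{q}
 q=1,\ \ Q\ge1,\ \ d\ge3,\qquad\mbox{or}\qquad q=\tfrac12,\ \ Q\ge4,\ \ d\ge8 .
\end{equation}
The second occurs only when twice the simple root is a root. We normalize the Laplacian on $K\backslash X$ so that $H_0$ has length one.\medskip

\noindent{\bf Fact 4} (\cite{La,GR}). The spectrum of the Laplacian in $(0,Q^2/4)$ consists of finitely many eigenvalues $\sigma(Q-\sigma)$, $0<\sigma<Q/2$, of finite multiplicity. If $F$ is a corresponding $L^2$ eigenfunction, regarded as a function on $X$, then
\begin{equation}\label{growth}
 |F(b_{-t}x)|+|(H_0F)(b_{-t}x)|\ll e^{\sigma t}\qquad(t\ge0),
\end{equation}
uniformly for $x$ in a compact set. Indeed, at depth $t$ in a cusp, $F$ is a multiple of $e^{\sigma t}$ plus a bounded function. Derivatives are controlled by elliptic regularity.\medskip

\noindent{\bf Fact 5} (\cite{Ko,Kn,Wa}). The function $F$ generates an irreducible representation with spherical function $O(e^{-\sigma t})$ at $b_t$. Let $I(\sigma)$ be the space of smooth functions on $G$ with $v(hmb_tn)=e^{-\sigma t}v(h)$ for $m\in M$ and $n\in N$, on which $G$ acts by left translation. If $\sigma<1$, then $I(\sigma)$ is irreducible and is the space of smooth vectors of that representation. The inner product is
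$$
 \la v,w\ra=\int_Kv\,\overline{\cI w}\,dk=\int_{\bar N}v\,\overline{\cI w}\,d\bar n ,
$$
where $\cI:I(\sigma)\to I(Q-\sigma)$ is the continuous intertwining operator preserving the function equal to $1$ on $K$. We identify this function with $F$, where $\|F\|=1$. There is a homogeneous norm on $\bar N$ such that $|b_t\bar nb_{-t}|=e^{-t}|\bar n|$, balls of radius $R$ have measure ${\rm const}\cdot R^Q$, and
$$
 |v(\bar n)|\ll(1+|\bar n|)^{-2\sigma}\sup_K|v|
$$
for $v\in I(\sigma)$. The same bound holds with $Q-\sigma$ in place of $\sigma$.

\begin{proposition}\label{prD}
Condition {\rm(D)} holds. If $G$ has rank at least two, it holds with no $F_l$.
\end{proposition}

{\em Proof}. In higher rank, $L^2_0(X)$ is tempered for $\SL_2(\R)$ by Fact 2. Then all smooth vectors are tame, as in the proof of Theorem~\ref{tm2}.

Let $G$ have rank one. Let $\{F_l\}$ be a real orthonormal basis of eigenfunctions for the eigenvalues $\sigma_l(Q-\sigma_l)$ with $0<\sigma_l<1/(2q)$. By (\ref{q}), $1/(2q)\le\min(1,Q/2)$, so the basis is finite. Put $\kappa_l=q\sigma_l<1/2$. Again by (\ref{q}), $2\sigma_l<d\kappa_l$.

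Let $\cH_l$ be the representation generated by $F_l$, and write
$$
 L^2_0(X)=\cH_0\oplus\bigoplus_l\cH_l .
$$
Almost every irreducible component of $\cH_0$ either has no $K$-fixed vector, or has a spherical function which is $O(e^{-(1/2-\eps)s})$ at $a_s=b_{qs}$. By Facts 1 and 3, $\cH_0$ is tempered for $\SL_2(\R)$. So its smooth vectors are tame.

For $\phi\in C_c^\infty(X)$, let $\phi_l\in I(\sigma_l)$ be the projection of $\phi$ to $\cH_l$, and define $D_l(\phi)=\phi_l(e)$. We fix $l$ and drop it from $F_l$, $\sigma_l$ and $\kappa_l$.

{\em Proof of} (a) {\em and} (b). For $v,w\in I(\sigma)$ and $t\ge0$,
$$
 \la\pi(b_{-t})v,w\ra=e^{-\sigma t}\int_{\bar N}v(b_t\bar nb_{-t})\,\overline{\cI w(\bar n)}\,d\bar n .
$$
Put $\alpha=1/(2q)-\sigma\in(0,1]$. As $v$ is smooth and bounded on $\bar N$,
$$
 |v(b_t\bar nb_{-t})-v(e)|\ll\min(1,e^{-t}|\bar n|)\le e^{-\alpha t}|\bar n|^\alpha .
$$
We have $\alpha+2\sigma<1/q\le Q$, so $|\bar n|^\alpha(1+|\bar n|)^{-2(Q-\sigma)}$ is integrable. Hence
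\begin{equation}\label{asym}
 \la\pi(b_{-t})v,w\ra=e^{-\sigma t}\,v(e)\int_{\bar N}\overline{\cI w}\,d\bar n+O(e^{-t/(2q)}),
\end{equation}
uniformly for $v,w$ in bounded subsets of $I(\sigma)$.

For $|t|\ge1$ write $u_t=k_1a_{-s}k_2$ with $k_1,k_2\in\SO(2)$ and $e^{s/2}\asymp|t|$. Since $u_t$ fixes the first basis vector $e_1$, the second coordinate of $k_2e_1$ has modulus at most $e^{-s/2}$. Changing the signs of both $k_i$ if necessary, we may assume that $k_2$ is within $O(1/|t|)$ of the identity. Apply (\ref{asym}) at time $qs$ to the vectors $\pi(k_2)v$ and $\pi(k_1^{-1})v$. Since $(\pi(k_2)v)(e)=v(e)+O(1/|t|)$, we get
$$
 |\la\pi(u_t)v,v\ra|\ll_v|v(e)|\,|t|^{-2\kappa}+|t|^{-1}.
$$
By (\ref{fejer}), the choice $v=F$ gives (b). Also, every $v$ with $v(e)=0$ is tame. This applies to $\phi_l-D_l(\phi)F$. A finite sum of tame vectors is tame, so (a) follows.

{\em Proof of} (c). Let $\phi$ be an $(r,L)$-atom, and put $m=\mu(\supp\phi)$ and $h(t)=\la\phi,\pi(b_t)F\ra$. We have $\int_{\bar N}\cI F>0$. So, by (\ref{asym}), $D_l(\phi)$ is a fixed multiple of $\lim_{t\to\infty}e^{\sigma t}h(t)$.

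For a suitable basis of root vectors $Z_i$ of the Lie algebra of $\bar N$, the Laplace equation in horospherical coordinates is
$$
 \Big(H_0^2+QH_0+\sum_iZ_i^2\Big)F=-\sigma(Q-\sigma)F .
$$
Here $\Ad(b_t)Z_i=e^{-w_it}Z_i$ with $w_i\in\{1,2\}$. Therefore
$$
 h''+Qh'+\sigma(Q-\sigma)h=-\sum_ie^{-2w_it}\la Z_i^2\phi,\pi(b_t)F\ra .
$$
Put $y(t)=e^{\sigma t}\big(h'+(Q-\sigma)h\big)$. Then $y'$ is $e^{\sigma t}$ times the left side of the last equation. By (\ref{growth}), for $t\ge0$,
$$
 |y(t)|\ll m\,e^{2\sigma t},\qquad |y'(t)|\ll m\,\rho^{-2}e^{(2\sigma-2)t}.
$$
Use the first bound at $t_0=\log(1/\rho)$ and integrate the second from $t_0$. Since $\sigma<1$, this gives $|y(t)|\ll m\rho^{-2\sigma}$ for all $t\ge t_0$. Finally, $(e^{(Q-\sigma)t}h)'=e^{(Q-2\sigma)t}y$ and $Q>2\sigma$. Hence $\lim e^{\sigma t}|h(t)|\ll m\rho^{-2\sigma}$. $\Box$\medskip

{\em Proof of Theorem~\ref{tm1}}. There are two cases.

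{\em Case 1}: all eigenvalues of $\Ad g$ have modulus one. The real Jordan decomposition gives $g=ku=uk$, where $k$ lies in a compact subgroup and $u$ is unipotent. Since the powers of $g$ are unbounded, $u\ne e$. By the Jacobson--Morozov theorem and the linearity of $G$, we have $u=\iota(u_1)$ for some $\iota:\SL_2(\R)\to G$.

Now $g^nx\in A_n$ if and only if $u^nx\in k^{-n}A_n$. The maps $k^{-n}$ preserve $\mu$, are uniformly bi-Lipschitz, and carry $Y$ into a fixed compact set. So $\{k^{-n}A_n\}$ is round, and Propositions~\ref{prD} and \ref{prU} give the result.

{\em Case 2}: $\Ad g$ has an eigenvalue off the unit circle. We verify (SP) by the usual argument, cf.~\cite{Do}. Since $|\det\Ad g|=1$, there is $\lambda>0$ with $\Lambda_k:=\|\Ad g^k\|\ge e^{\lambda|k|}$ for all $k\in\Z$. We may assume that all $r_n\le1$.

Take $m,n$ with $0<r_n\le r_m$, and put $k=n-m$ and $r=r_m$. Choose unit vectors $Z,Z'\in{\mathfrak g}$ with $\Ad(g^k)Z=\Lambda_kZ'$. By the invariance of $\mu$ and (\ref{one}),
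\begin{align*}
 \mu(A_m\cap g^{-k}A_n)
 &\le\frac1r\int_{B(y_m,2r)}\int_0^r1_{A_n}\big(\exp(t\Lambda_kZ')g^kz\big)\,dt\,d\mu(z)\\
 &\ll r^{d-1}\Lambda_k^{-1}r_n(1+\Lambda_kr).
\end{align*}
Hence
\begin{equation}\label{short}
 |R_{mn}|\ll r_m^d\,(e^{-\lambda|k|}+r_n).
\end{equation}

On the other hand, the correlations of smooth functions under $g^k$ decay exponentially in terms of a Sobolev norm of some finite order $p$ \cite[\S3]{KM}. Replace both indicators by their images under $J_t$. The error in $L^1$ is $O(t)$, and the Sobolev norms are $O(t^{-p})$. Taking $t$ exponentially small in $|k|$ at a slow enough rate, we get $|R_{mn}|\ll e^{-\lambda'|k|}$ for some $\lambda'>0$.

Use this bound if $r_n^d\ge e^{-\lambda'|k|/2}$, and (\ref{short}) otherwise. In both cases
$$
 |R_{mn}|\ll\big(\mu(A_m)+\mu(A_n)\big)e^{-\lambda''|m-n|}
$$
with some $\lambda''>0$. This proves (SP), and Lemma~\ref{lmAS} applies with $\theta=1/2$. $\Box$\medskip

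{\em Proof of Corollary~\ref{cor}}. If the powers of $g$ are unbounded, then $T$ is ergodic by Moore's theorem, and Theorem~\ref{tm1} applies. Otherwise $g$ lies in a compact subgroup, whose orbits have measure zero. The union of the orbits of this subgroup through a small ball $B$ is then an invariant set of measure strictly between $0$ and $1$. So $T$ is not ergodic, and the constant sequence $B$ is not BC. $\Box$\medskip

{\em Proof of Theorem~\ref{tm3}}. Regard $X$ as the space of unimodular lattices in $\R^2$. For $A\subset\R^2$, let $\hat A$ be the set of lattices with a primitive vector in $A$. By Siegel's formula, $\mu(\hat A)\ll|A|$. If $A$ lies in the open unit disc, then also $\mu(\hat A)\gg|A|$, since a lattice has at most two primitive vectors there.

Write $D(v,t)$ for discs in $\R^2$. There are constants $c_1,c_2>0$ such that, whenever $x$ has a primitive vector $v$ and $|v|^2/c_2\le r\le1$,
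\begin{equation}\label{cusp}
 \hat D(v,c_2r|v|)\subset B(x,r)\subset\hat D(v,c_1r|v|).
\end{equation}
The second inclusion is clear. For the first, note that any $v'\in D(v,c_2r|v|)$ is the image of $v$ under an element of $B_G(r/2)$. Two lattices with the same primitive vector $v'$ differ by a shear $w\mapsto w+t\det(v',w)v'$ with $|t|\le1$. This shear is within $O(|v'|^2)$ of the identity.

By the theorem of Besicovitch (see \cite{Ka}), there is a compact set ${\cal K}\subset\R^2$ of area zero which contains, for every $t\in[0,1]$, a segment
$$
 \{(p(t)-ty,\,y):\ 0\le y\le1\}.
$$
After a translation we may assume that $1\le p(t)\le C$. Let $\eps_N$ be the area of the $1/N$-neighborhood of ${\cal K}$, so that $\eps_N\to0$. For $1\le n\le N$ consider the unit square
$$
 Q_n=[Np(n/N)-\tfrac12,\,Np(n/N)+\tfrac12]\times[0,1].
$$
All the parallelograms $u_{-n}Q_n$ lie in the image of that neighborhood under $\diag(N,1)$. So their union has area at most $N\eps_N$.

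Let $v_n$ be the center of the square $\eta Q_n$, where $\eta>0$. Then $|v_n|\asymp\eta N$. Choose a lattice $x_n$ with primitive vector $v_n$, and put $B_n=B(x_n,c/N)$. If the constant $c$ is small, and $\eta$ is small in terms of $N$, then (\ref{cusp}) gives $B_n\subset\widehat{\eta Q_n}$ and $\mu(B_n)\gg\eta^2$. Hence
\begin{equation}\label{kak}
 \mu\Big(\bigcup_{n=1}^NT^{-n}B_n\Big)\ll\eta^2N\eps_N\ll\eps_N\sum_{n=1}^N\mu(B_n).
\end{equation}
We may also assume that the last sum is at most $1$.

We now build the sequence in stages. At stage $k$ choose $N\ge k$ with $\eps_N\le k^{-2}$. Repeat the block $B_1,\dots,B_N$ until the measures in this stage add up to a number between $1$ and $2$. The sum of all the measures diverges. The left side of (\ref{kak}) is unchanged when the block is shifted in time. So the set of points that hit a target of stage $k$ has measure $O(k^{-2})$, and almost every point does so for only finitely many $k$. $\Box$

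\end{document}
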